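\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}\mathbb{P}}

\title{Equivariant pairs of pants and Poisson brackets of partitions of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Entov, Polterovich and Zapolsky proved that on a class of closed symplectic manifolds, a partition of unity into $N$ functions with displaceable supports contains a pair whose Poisson bracket has norm at least of order $N^{-3}$. They asked whether this rate can be improved. We answer their question in all dimensions, by showing that the optimal rate is $N^{-2+o(1)}$. We obtain the same rate, normalized by the displacement energy, on every closed symplectically aspherical manifold. This second result rests on a convexity inequality for spectral invariants, whose constant depends only on the dimension and whose proof uses $\Z/p$-equivariant Floer cohomology.
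\end{abstract}

\section{Introduction and main results}

\subsection{Bounds on Poisson brackets}

The non-displaceable fiber theorem of Entov and Polterovich \cite{EP} implies that on a closed symplectic manifold, functions with displaceable supports that sum to one cannot all Poisson commute. Quantitative forms of this fact are a central topic of function theory on symplectic manifolds, and they control the noise of quantum measurements that localize a particle in phase space \cite{P,PR}. In this paper we determine the polynomial rate at which this non-commutativity can decay as the number of functions grows.

Throughout, $(M^{2n},\omega)$ is a closed connected symplectic manifold with $n\geq1$, and $\|\cdot\|$ is the uniform norm. A compact set is displaceable if some Hamiltonian diffeomorphism moves it off itself. Its displacement energy is the infimum of the Hofer norms of such diffeomorphisms. For smooth functions $F_1,\dots,F_N$ put
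\[ \beta(F_1,\dots,F_N)=\max_{i,j}\|\{F_i,F_j\}\| .\]
A partition of unity is a collection of smooth functions $\rho_i\geq0$ with $\rho_1+\dots+\rho_N=1$.

Entov, Polterovich and Zapolsky \cite{EPZ} consider manifolds, such as $\CP^n$, on which Floer theory provides a Calabi quasi-morphism. The associated quasi-state $\zeta:C^\infty(M)\to\R$ has $\zeta(1)=1$ and vanishes on functions with displaceable support. They show that for some $C>0$ it satisfies
\begin{equation}\label{pbIneq}
\zeta(F+G)\leq\zeta(F)+\zeta(G)+\sqrt{C\|\{F,G\}\|}
\end{equation}
for all $F,G$. They deduce that partitions of unity with displaceable supports obey
\[ \beta(\rho_1,\dots,\rho_N)\geq \frac{\mathrm{const}}{N^3}, \]
and they ask whether this can be improved asymptotically in $N$ \cite[Question 5.3]{EPZ}. A simple example shows that one cannot do better than $N^{-2}$.

For surfaces, Buhovsky, Logunov and Tanny \cite{BLT} proved a lower bound of order $N^{-2}$, by counting intersections of level curves (see also \cite{Pa}). In higher dimensions there are bounds that depend on the intersection pattern of the supports \cite{P,Sey}, but to our knowledge the exponent $3$ has not been improved for general partitions. Our first result answers the question in its original setting.

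\begin{theorem}\label{quasiStateTheorem}
Suppose that $M$ carries a functional $\zeta$ that has $\zeta(1)=1$, vanishes on functions with displaceable support, and satisfies \eqref{pbIneq}. Then every partition of unity with displaceable supports satisfies
\[ \beta(\rho_1,\dots,\rho_N)\geq\frac{4}{C\,N^2\lceil\log_2N\rceil^2}. \]
\end{theorem}

The proof is short, and consists of summing the functions along a binary tree. However, quasi-states satisfying \eqref{pbIneq} do not always exist. For instance, Dickstein \cite{D} showed that certain irrational four-tori have none. In their absence one uses spectral invariants, and the triangle inequality (cf.\ \cite[Section 9.2]{PR}) gives a bound of order $1/(eN^3)$, where $e$ bounds the displacement energies. Here the order of summation does not help, because each of the $N$ functions contributes an error $e$. Our main result overcomes this loss on symplectically aspherical manifolds, meaning those on which $\omega$ and $c_1$ vanish on $\pi_2(M)$.

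\begin{theorem}\label{asphericalTheorem}
Let $M^{2n}$ be symplectically aspherical, and put $\kappa=4n+2$. Every partition of unity whose supports have displacement energy at most $e>0$ satisfies
\[ \beta(\rho_1,\dots,\rho_N)\geq\frac{\exp\big(-5\sqrt{\log\kappa\cdot\log N}\big)}{32\,\kappa^2\,e\,N^2}. \]
\end{theorem}

Let $\beta_N(e)$ be the infimum of $\beta(\rho_1,\dots,\rho_N)$ over all partitions of unity whose supports have displacement energy at most $e$.

\begin{corollary}\label{exponentCorollary}
Let $M$ be as in Theorem \ref{quasiStateTheorem} or as in Theorem \ref{asphericalTheorem}. Then for every $e>0$,
\[ \lim_{N\to\infty}\frac{\log\beta_N(e)}{\log N}=-2 .\]
\end{corollary}

\begin{remark}
The exponent is therefore sharp. We do not know whether the sub-polynomial factors in the two theorems can be removed when $n\geq2$, and we make no claim about manifolds outside these two classes.
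\end{remark}

\subsection{Convexity of spectral invariants}

Let $M$ be symplectically aspherical and let $p$ be an odd prime. Denote by $c(H)$ the spectral invariant of a Hamiltonian $H$ associated with the unit of $H^*(M;\F_p)$. Theorem \ref{asphericalTheorem} is obtained by iterating the following inequality.

\begin{theorem}\label{convexityTheorem}
For all non-negative $F_1,\dots,F_p\in C^\infty(M)$,
\[ c\Big(\frac{F_1+\dots+F_p}{p}\Big)\leq(4n+2)\Big(\max_jc(F_j)+\frac p2\,\beta(F_1,\dots,F_p)\Big). \]
\end{theorem}

\begin{remark}
The point is that the factor $4n+2$ does not depend on $p$. Even for commuting functions, the triangle inequality only gives the bound $\sum_jc(F_j/p)$. This can be as large as $p\max_jc(F_j)$, since the spectral invariant of a function with displaceable support saturates when the function is scaled up.
\end{remark}

To prove Theorem \ref{convexityTheorem} we pass to the $p$-th iterate of the flow of the average. The equivariant pair-of-pants product of Seidel \cite{Se} and Shelukhin--Zhao \cite{SZ} produces there a class of degree $2np$, which records $p$ times the spectral invariant that we wish to bound. We then switch the $p$ functions off one at a time. Each function costs a bounded amount of action, and so does each cell of the classifying space up to dimension $2np$. The key observation is that the total cost is governed by the sum $p+2np$, and not by the product of these two numbers.

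The comparison of equivariant and ordinary action filtrations appears in Shelukhin's work on the Hofer--Zehnder conjecture \cite{Sh2}. Steenrod squares of the point class were applied to pseudo-rotations in \cite{Sh1,CGG}. The interleaving argument in Lemma \ref{coneLemma} is that of Kislev and Shelukhin \cite{KS}.

\subsection{Organization of the paper}
Section \ref{preliminariesSection} lists the facts about ordinary and equivariant Floer cohomology that we use. Theorem \ref{convexityTheorem} is proved in Section \ref{averagesSection}. Section \ref{partitionsSection} contains the proofs of Theorems \ref{quasiStateTheorem} and \ref{asphericalTheorem} and of Corollary \ref{exponentCorollary}.

\section{Preliminaries}\label{preliminariesSection}

In this section and the next, $M$ is symplectically aspherical, $p$ is an odd prime, and all coefficients are in $\F_p$.

\subsection{Hamiltonian Floer cohomology}

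By a filtered complex we mean a cochain complex $C$ with a homogeneous basis, each element of which has a real action, such that the span $C^{<a}$ of the basis elements of action less than $a$ is a subcomplex for every $a$. Filtered maps are those that preserve these subcomplexes. We write $\iota$ for the maps induced on cohomology by the inclusions $C^{<a}\subset C^{<b}$.

We call $C$ \emph{$\sigma$-acyclic} if $\iota:H(C^{<a})\to H(C^{<a+\sigma})$ vanishes for every $a$. Suppose that a subcomplex spanned by basis elements is $\sigma$-acyclic, and that the quotient by it is $\sigma'$-acyclic. Then the long exact sequence shows that $C$ is $(\sigma+\sigma')$-acyclic.

Let $H$ be a $1$-periodic non-degenerate Hamiltonian with flow $\phi_H^t$. Its Floer complex $CF(H)$ is a filtered complex, generated by the contractible $1$-periodic orbits. We grade it so that the differential has degree $1$ and $HF^*(H)\cong H^*(M)$. We choose the sign of the action so that a constant orbit $x$ has action $\int_0^1H_t(x)\,dt$ and the differential lowers the action. We write $HF^{<a}(H)$ for the cohomology of $CF(H)^{<a}$. These groups extend to degenerate Hamiltonians by approximation, and $HF^{<a}(0)=H^*(M)$ for $a>0$.

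We use two standard structures (see \cite{Sch,KS}). First, if $H'\leq H$, there is a filtered continuation map $CF(H)\to CF(H')$, which is compatible with the identifications with $H^*(M)$.

Second, suppose that $H$ and $L$ vanish near integer times, and let
\[ (H\#L)_t=H_t+L_t\circ(\phi_H^t)^{-1} \]
be the Hamiltonian generating $\phi_H^t\phi_L^t$. There is a pair-of-pants product
\[ \ast:HF^{<a}(H)\otimes HF^{<b}(L)\to HF^{<a+b}(H\#L). \]
It is associative, and it becomes the cup product when the filtration is forgotten. For $b>0$, the product with $1\in HF^{<b}(0)$ is the map $\iota$. For fixed $H$, the product commutes with the continuation maps associated with $L'\leq L$ and $H\#L'\leq H\#L$.

\subsection{Spectral invariants}

For $0\neq\alpha\in H^*(M)$, the spectral invariant $c(\alpha,H)$ is the infimum of those $a$ for which $\alpha$ lies in the image of $HF^{<a}(H)$. We put $c(H)=c(1,H)$, and we denote by $\mu\in H^{2n}(M)$ the class dual to a point. The last property below is proved in \cite{FGS,U}, and for the others we refer to \cite{Sch,PR}.

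\begin{proposition}\label{spectralProposition}
Spectral invariants have the following properties.
\begin{description}
\item[Normalization] $c(s)=s$ for a constant function $s$.
\item[Monotonicity] If $H'\leq H$, then $c(\alpha,H')\leq c(\alpha,H)$.
\item[Continuity] $|c(\alpha,H)-c(\alpha,H')|\leq\int_0^1\|H_t-H'_t\|\,dt$.
\item[Reparametrization] If $B:[0,1]\to[0,1]$ is smooth, non-decreasing and onto, then $B'(t)H_{B(t)}$ and $H_t$ have the same spectral invariants.
\item[Duality] $c(\mu,-G)=-c(G)$ for $G\in C^\infty(M)$.
\item[Energy bound] If the support of $G\in C^\infty(M)$ has displacement energy at most $e$, then $c(G)\leq e$.
\end{description}
\end{proposition}

\subsection{Equivariant Floer cohomology}

Let $H$ be $1$-periodic, and suppose that its iterate $H^{(p)}_t=pH_{pt}$ is non-degenerate. The group $\Z/p$ acts on the loop space by rotation, and this action preserves the action functional of $H^{(p)}$. The equivariant Floer complex is
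\[ CF_{\Z/p}(H^{(p)})=CF(H^{(p)})\otimes\F_p[[u]]\langle\theta\rangle,\qquad\deg u=2,\quad\deg\theta=1,\quad\theta^2=0. \]
A generator $x\,u^i\theta^k$ has the same action as $x$. We call $2i+k$ its \emph{weight}. Since $CF(H^{(p)})$ is finite dimensional, only finitely many weights occur in each degree.

The following is due to Shelukhin and Zhao \cite{SZ}, who extended the construction of Seidel \cite{Se} for $p=2$. We state it in our conventions for the action and the grading.

\begin{proposition}\label{equivariantProposition}
The equivariant complex has the following properties.
\begin{description}
\item[Differential] The differential does not increase action and does not decrease weight. Its weight-preserving part is, in each weight, the ordinary Floer differential of $H^{(p)}$.
\item[Continuation] If $H'\leq H$, there is a filtered chain map $CF_{\Z/p}(H^{(p)})\to CF_{\Z/p}(H'^{(p)})$ that does not decrease weight. Its weight-preserving part is, in each weight, an ordinary continuation map.
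\item[Product] There is a filtered, degree-preserving, $\F_p[[u]]$-linear chain map
\[ \mathcal P:C^*\big(\Z/p;CF(H)^{\otimes p}\big)\to CF_{\Z/p}(H^{(p)}), \]
which induces an isomorphism on cohomology after $u$ is inverted.
\end{description}
\end{proposition}

Here the source of $\mathcal P$ is the group cochain complex for the cyclic permutation of the factors, and the action of a tensor product of orbits is the sum of their actions. We only need one consequence of the last property.

\begin{corollary}\label{powerCorollary}
If $a>c(\mu,H)$, then $CF_{\Z/p}(H^{(p)})^{<pa}$ contains a cocycle of degree $2np$ that is not exact in $CF_{\Z/p}(H^{(p)})$.
\end{corollary}

\begin{proof}
Let $x\in CF(H)^{<a}$ be a cocycle of degree $2n$ representing $\mu$. Then $x^{\otimes p}$ is invariant, so it is a cocycle of degree $2np$ in the source of $\mathcal P$. Choose a chain map $\lambda:CF(H)\to\F_p[-2n]$ with $\lambda(x)=1$. The map $\lambda^{\otimes p}$ is equivariant. Up to a shift of degree, it sends the class of $x^{\otimes p}$ to $1\in H^*(\Z/p;\F_p)$, which is not killed by any power of $u$. Hence $\mathcal P(x^{\otimes p})$ is the required cocycle.
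\end{proof}

\section{Spectral invariants of averages}\label{averagesSection}

In this section we prove Theorem \ref{convexityTheorem}. We begin with the cost of a single, non-equivariant, continuation map.

\begin{lemma}\label{coneLemma}
Let $A'\leq A$ be non-degenerate Hamiltonians that vanish near integer times, and put $L_t=(A_t-A'_t)\circ\phi_{A'}^t$. If $\tau>c(L)$, then the cone of the continuation map $CF(A)\to CF(A')$ is $2\tau$-acyclic.
\end{lemma}

\begin{proof}
The Hamiltonian $L\geq0$ generates $(\phi_{A'}^t)^{-1}\phi_A^t$. The inverse flow is generated by $\overline L_t=(A'_t-A_t)\circ\phi_A^t\leq0$. Thus
\[ A'\#L=A,\qquad A\#\overline L=A',\qquad L\#\overline L=\overline L\#L=0. \]
Note that $\tau>0$ by monotonicity. Pick $\delta>0$ with $c(L)<\tau-\delta$, and pick $x\in HF^{<\tau-\delta}(L)$ representing the unit. Let $y\in HF^{<\delta}(\overline L)$ be the image of $1\in HF^{<\delta}(0)$ under continuation. Both $x\ast y$ and $y\ast x$ equal $1$ in $HF^{<\tau}(0)=H^*(M)$.

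Denote by $f:HF^{<a}(A)\to HF^{<a}(A')$ the continuation map. As the product commutes with continuation, we have $v\ast y=\iota f(v)$ for all $v$. If $v\in HF^{<a}(A)$ and $f(v)=0$, then the image of $v$ at level $a+\tau$ is
\[ v\ast(y\ast x)=(v\ast y)\ast x=0. \]
If $w\in HF^{<a}(A')$, then the image of $w$ at level $a+\tau$ is
\[ w\ast(x\ast y)=(w\ast x)\ast y=f(\iota(w\ast x)). \]
So raising the level by $\tau$ kills both the kernel and the cokernel of $f$. At each level the cohomology of the cone is an extension of the kernel by the cokernel, naturally in the level. Hence raising the level by $2\tau$ kills it.
\end{proof}

The next lemma is purely algebraic. It shows that the number of continuation maps and the number of weights contribute additively.

\begin{lemma}\label{telescopeLemma}
Let $C_0,\dots,C_K$ be filtered complexes whose basis elements carry weights in $\{0,\dots,m\}$, and let $f_j:C_{j-1}\to C_j$ be filtered chain maps. Assume that the differentials and the maps $f_j$ do not decrease weight. Assume also that for all $j$ and $w$, the map induced by $f_j$ between the associated graded complexes of weight $w$ has a $\sigma$-acyclic cone.

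If $C_K^{<a}$ contains a cocycle that is not exact in $C_K$, then
\[ C_0^{<a+(K+m)\sigma}\neq0. \]
\end{lemma}

\begin{proof}
Form the mapping telescope
\[ T=C_0\oplus\bigoplus_{j=1}^K\big(s_jC_{j-1}\oplus C_j\big). \]
Here $s_jx$ is a copy of $x\in C_{j-1}$ with the same action and weight, and with degree lowered by one. Each $C_j$ keeps its differential, and
\[ d(s_jx)=f_j(x)-x-s_j(dx). \]
Define $r:T\to C_K$ to be $f_K\circ\dots\circ f_{j+1}$ on $C_j$ and zero on $s_jC_{j-1}$. This is a chain map that restricts to the identity on $C_K$. Therefore the given cocycle $z\in C_K^{<a}$ is not exact in $T$.

Consider the quotient $E=T/C_0$. To a basis element of weight $w$ in $s_jC_{j-1}\oplus C_j$ assign the index $w-j$. The index takes values in $\{-K,\dots,m-1\}$, a set of $K+m$ elements.

The differential of $E$ does not decrease the index. Indeed, the term $-x$ in $d(s_jx)$ vanishes in $E$ if $j=1$, and otherwise it preserves $w$ and lowers $j$ by one. All other terms preserve $j$ and do not decrease $w$. It follows also that the index-preserving part of the differential preserves both $j$ and $w$. So the associated graded complex of index $i$ is the direct sum, over the pairs with $w-j=i$, of the cones in the hypothesis. A direct sum of $\sigma$-acyclic complexes is $\sigma$-acyclic. We conclude that $E$ is $(K+m)\sigma$-acyclic.

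Put $b=a+(K+m)\sigma$. The image of $z$ is exact in $E^{<b}$, so $z=dv+z_0$ with $v\in T^{<b}$ and $z_0\in C_0^{<b}$. Since $z$ is not exact in $T$, we have $z_0\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convexityTheorem}]
Put $\beta=\beta(F_1,\dots,F_p)$, $G_0=0$ and $G_j=(F_1+\dots+F_j)/p$. Fix $\varepsilon>0$ and
\[ \tau>\max_jc(F_j)+\frac p2\,\beta. \]
We will show that $c(G_p)\leq(4n+2)\tau+2\varepsilon$, which implies the theorem.

\medskip
\noindent\underline{Step I:} We choose the Hamiltonians.
Let $\chi\geq0$ be a smooth $1$-periodic function of time that vanishes near the integers and has $\int_0^1\chi=1$. For a decreasing sequence $H_0\geq\dots\geq H_p$ of $1$-periodic Hamiltonians, write
\[ L_j=\big(H_{j-1}^{(p)}-H_j^{(p)}\big)\circ\phi^t_{H_j^{(p)}},\qquad j=1,\dots,p. \]

First take $H_j=-\chi(t)G_j$. With $B(t)=\int_0^t\chi(ps)\,ds$ we get
\[ L_j=B'(t)\,F_j\circ\phi_{-pG_j}^{B(t)}, \]
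which is a reparametrization of $F_j\circ\phi^t_{-pG_j}$. Moreover,
\[ \|F_j\circ\phi^t_{-pG_j}-F_j\|\leq t\,\|\{F_j,F_1+\dots+F_j\}\|\leq tp\beta. \]
By Proposition \ref{spectralProposition}, $c(L_j)\leq c(F_j)+p\beta/2<\tau$ and $c(\mu,H_p)=-c(G_p)$.

Now we perturb. Take $H_j=\chi(t)h_j$, where $h_j$ is a generic, time-dependent, $C^\infty$-small perturbation of $-G_j-j\eta$, and $\eta>0$ is small. For $h_0$ we take a $C^2$-small Morse function. If the perturbations are small compared with $\eta$, the sequence $H_j$ is still decreasing. By continuity of spectral invariants we can arrange the following.
\begin{enumerate}
\item[(a)] Every $H_j^{(p)}$ is non-degenerate, and $c(L_j)<\tau$ for $j=1,\dots,p$.
\item[(b)] $c(\mu,H_p)<-c(G_p)+\varepsilon$.
\item[(c)] All $1$-periodic orbits of $H_0^{(p)}$ are constant and have action greater than $-\varepsilon$.
\end{enumerate}

\noindent\underline{Step II:} We truncate the equivariant complexes.
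Put $m=2np$. Let $W_j\subset CF_{\Z/p}(H_j^{(p)})$ be the subcomplex of weights greater than $m$, and let
\[ C_j=CF_{\Z/p}(H_j^{(p)})/W_j. \]
By (b) and Corollary \ref{powerCorollary}, there is a non-exact cocycle $z\in CF_{\Z/p}(H_p^{(p)})$ of degree $m$ and of action less than
\[ a=p\,\big(-c(G_p)+\varepsilon\big). \]

We claim that $z$ remains non-exact in $C_p$. In degree $m$, the associated graded complex of weight $w$ has cohomology $H^{m-w}(M)$, and this vanishes for $w>m$. Since only finitely many weights occur in each degree, $H^m(W_p)=0$. Hence the projection to $C_p$ is injective on cohomology of degree $m$, which proves the claim.

\medskip
\noindent\underline{Step III:} We compare the two ends of the sequence.
The equivariant continuation maps descend to maps $f_j:C_{j-1}\to C_j$. In each weight, $f_j$ induces an ordinary continuation map from $H_{j-1}^{(p)}$ to $H_j^{(p)}$. By (a) and Lemma \ref{coneLemma}, the cone of that map is $2\tau$-acyclic.

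Thus Lemma \ref{telescopeLemma} applies with $K=p$ and $\sigma=2\tau$. It gives a generator of $C_0$ with action less than $a+2\tau(p+2np)$. By (c),
\[ -\varepsilon<p\,\big(-c(G_p)+\varepsilon\big)+p\,(4n+2)\tau. \]
Dividing by $p$ gives $c(G_p)\leq(4n+2)\tau+2\varepsilon$, as required.
\end{proof}

\section{Partitions of unity}\label{partitionsSection}

We prove the two lower bounds, and then recall the example that shows that their exponent is optimal. Write $\beta=\beta(\rho_1,\dots,\rho_N)$. Note that $N\geq2$, because $M$ is not displaceable.

\subsection{Bound in the presence of a quasi-state}

\begin{proof}[Proof of Theorem \ref{quasiStateTheorem}]
We show by induction on $k$ that for every $I\subset\{1,\dots,N\}$ with $k$ elements,
\begin{equation}\label{treeIneq}
\zeta\Big(\sum_{i\in I}\rho_i\Big)\leq\frac k2\,\lceil\log_2k\rceil\sqrt{C\beta}.
\end{equation}
For $k=1$ both sides vanish. For $k\geq2$, split $I$ into sets of sizes $k_1=\lfloor k/2\rfloor$ and $k_2=\lceil k/2\rceil$. The bracket of the two corresponding sums has norm at most $k_1k_2\beta\leq k^2\beta/4$. Also $\lceil\log_2k_i\rceil\leq\lceil\log_2k\rceil-1$. By \eqref{pbIneq} and the induction hypothesis,
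\[ \zeta\Big(\sum_{i\in I}\rho_i\Big)\leq\frac{k_1+k_2}2\big(\lceil\log_2k\rceil-1\big)\sqrt{C\beta}+\frac k2\sqrt{C\beta}, \]
which is \eqref{treeIneq}. For $k=N$ the left-hand side of \eqref{treeIneq} equals $1$, and the theorem follows.
\end{proof}

\begin{remark}
Estimates with a logarithmic loss of this kind are classical for quasi-linear maps on $\ell^1$ \cite{K}. Ribe's entropy function \cite{R} shows that the logarithm is necessary in that setting.
\end{remark}

\subsection{Bound on aspherical manifolds}

\begin{proof}[Proof of Theorem \ref{asphericalTheorem}]
Let $p$ be an odd prime, to be chosen below, and let $\ell=\lceil\log N/\log p\rceil$. Add zero functions to the partition so that it has $p^\ell$ members. This does not change $\beta$. Fix $s>0$.

For $0\leq k\leq\ell$, divide the list $s\rho_1,\dots,s\rho_{p^\ell}$ into consecutive blocks of length $p^k$, and take the average of each block. Let $a_k$ be the maximum of $c$ over these averages. The energy bound gives $a_0\leq e$. The only average at level $\ell$ is the constant $s/p^\ell$, so $a_\ell=s/p^\ell$.

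Every average at level $k+1$ is the mean of $p$ averages at level $k$. These are non-negative, and by bilinearity their pairwise brackets have norm at most $s^2\beta$. So Theorem \ref{convexityTheorem} gives
\[ a_{k+1}\leq\kappa\Big(a_k+\frac p2\,s^2\beta\Big). \]
Since $\kappa+\dots+\kappa^\ell\leq2\kappa^\ell$, we obtain
\[ \frac s{p^\ell}\leq\kappa^\ell\big(e+p\,s^2\beta\big). \]
For $s=2e(\kappa p)^\ell$ this reads $e\leq ps^2\beta$, that is,
\begin{equation}\label{primeBound}
\beta\geq\frac1{4\,e\,p\,(\kappa p)^{2\ell}}.
\end{equation}

It remains to choose $p$. Put $x=\exp\sqrt{\log\kappa\cdot\log N}$. Since $\kappa\geq6$ and $N\geq2$, we have $x>2$. By Bertrand's postulate there is a prime $p$ with $x<p\leq2x$, and it is odd. For this prime,
\[ p^\ell\leq pN\leq2xN,\qquad\kappa^\ell\leq\kappa^{1+\log N/\log x}=\kappa x. \]
Substituting into \eqref{primeBound} gives
\[ \beta\geq\frac1{32\,\kappa^2\,e\,x^5N^2}, \]
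which is the desired bound.
\end{proof}

\subsection{Sharpness of the exponent}

\begin{proof}[Proof of Corollary \ref{exponentCorollary}]
Theorems \ref{quasiStateTheorem} and \ref{asphericalTheorem} show that the lower limit is at least $-2$. For the upper limit we use the example from \cite[Section 5]{EPZ}.

Fix a partition of unity $\psi_1,\dots,\psi_d$ supported in Darboux balls of displacement energy at most $e$. For $N\geq d$, write $N=N_1+\dots+N_d$ with every $N_i\geq\lfloor N/d\rfloor$. Replace each $\psi_i$ by $N_i$ copies of $\psi_i/N_i$. This is a partition of unity with $N$ members and the same supports. Hence
\[ \beta_N(e)\leq\frac{\beta(\psi_1,\dots,\psi_d)}{\lfloor N/d\rfloor^2}, \]
and the upper limit is at most $-2$.
\end{proof}

\end{document}
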